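\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\jet}{jet}

\title[Constant mean curvature with arbitrary asymptotic boundary]{Complete hypersurfaces of constant mean curvature with arbitrary asymptotic boundary in hyperbolic space}
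\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which closed subsets of the ideal boundary of $\Hy^{n+1}$, $n\geq2$, bound a connected, properly embedded hypersurface of constant mean curvature $H\geq1$. For $H>1$ every closed set occurs except a single point, and for $H=1$ every nonempty closed set occurs. The existence result for $H>1$ extends to all rank one symmetric spaces of noncompact type, for every mean curvature larger than that of horospheres. The proof is a gluing construction with infinitely many scales. Each point of a countable dense subset is reached by a half-infinite chain of spheres, or by one horosphere, attached through small catenoidal necks. The main difficulty is that every chain must end exactly at its prescribed point. We achieve this by prescribing at each neck the flux of the solvable group fixing that point, which also makes the infinite system of balancing equations triangular at leading order.
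\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical question in hyperbolic geometry, the asymptotic Plateau problem, asks which subsets of the sphere at infinity bound complete hypersurfaces of a given constant mean curvature $H$. Anderson \cite{An} solved it for $H=0$ and closed submanifolds at infinity. Tonegawa \cite{To} and Guan and Spruck \cite{GS} treated the range $|H|<1$. Here $H$ is the average of the principal curvatures, so horospheres have $H=1$ and geodesic spheres have $H>1$.

For $H\geq1$ the problem changes character. The equidistant hypersurfaces that serve as barriers are no longer available, and for $H>1$ no solution extends as a $C^2$ manifold with boundary to the sphere at infinity. We refer to do Carmo, Gomes and Thorbergsson \cite{dCGT} for the influence of boundary regularity on $H$. In this range, solutions with simple topology have very small boundaries. In $\Hy^3$, a properly embedded surface of finite topology has finitely many ideal points. This follows from the work of Korevaar, Kusner, Meeks and Solomon \cite{KKMS} for $H>1$, and of Collin, Hauswirth and Rosenberg \cite{CHR} for $H=1$.

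We now fix the terminology. Let $X$ be a rank one symmetric space of noncompact type of dimension $n+1\geq3$, with visual compactification $\overline X=X\cup\partial_\infty X$. The asymptotic boundary $\partial_\infty\Sigma$ of a set $\Sigma\subset X$ is the set of its accumulation points in $\partial_\infty X$. For a closed set $\Lambda\subset\partial_\infty X$, let
\[
\mathcal M_{H,\Lambda}(X)=\left\{\Sigma\subset X:\ \begin{array}{l}\Sigma\text{ is a smooth, connected, properly embedded hypersurface}\\ \text{of constant mean curvature }H\text{ with }\partial_\infty\Sigma=\Lambda\end{array}\right\}.
\]
Such hypersurfaces are complete. Our main theorem decides when this set is nonempty in hyperbolic space, for all $H\geq1$.

\begin{maintheorem}\label{thm:1}
Let $n\geq2$ and let $\Lambda\subset\partial_\infty\Hy^{n+1}$ be closed.
\begin{itemize}
\item[(i)] If $H>1$, then $\mathcal M_{H,\Lambda}(\Hy^{n+1})\neq\varnothing$ if and only if $\Lambda$ is not a single point.
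\item[(ii)] If $H=1$, then $\mathcal M_{H,\Lambda}(\Hy^{n+1})\neq\varnothing$ if and only if $\Lambda\neq\varnothing$.
\end{itemize}
\end{maintheorem}

Thus there is no restriction on the dimension, the regularity or the position of $\Lambda$. It may be a Cantor set, an arc, a round sphere or a set with interior. The existence part of (i) is a special case of the next result, in which $H_\infty$ denotes the mean curvature of the horospheres of $X$.

\begin{maintheorem}\label{thm:2}
Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space of dimension at least three, and let $H>H_\infty$. Then $\mathcal M_{H,\Lambda}(X)\neq\varnothing$ for every closed set $\Lambda\subset\partial_\infty X$ with at least two points.
\end{maintheorem}

The exception in Theorem~\ref{thm:1}(i) is due to do Carmo and Lawson \cite{dCL}.

\begin{theoremletter}\label{thm:A}
A connected, properly embedded hypersurface of constant mean curvature in $\Hy^{n+1}$ whose asymptotic boundary is one point is a horosphere.
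\end{theoremletter}

The closest earlier existence results concern finite sets. Two points bound the rotational Delaunay hypersurfaces of Hsiang \cite{Hs}. For $H>1$, Raujouan \cite{Ra} constructed surfaces in $\Hy^3$ with any finite number of Delaunay ends. In his first family the limiting axes are balanced and pass through one point, and the surfaces are embedded under a condition on the angles. For $H=1$, Pacard and Pimentel \cite{PP} and Traizet \cite{Tr} desingularized finite horosphere packings in $\Hy^3$. Infinite asymptotic boundaries arise by lifting hypersurfaces from quotients, but they are then invariant under a discrete group. To our knowledge, no earlier construction with $H\geq1$ prescribes a general closed set.

Our strategy is as follows. Choose a dense sequence $\xi_1,\xi_2,\dots$ in $\Lambda$, and suppose that we have a solution with ideal points $\xi_1,\dots,\xi_k$. We inflate a horoball centered at $\xi_{k+1}$ until it first touches the solution. If $H>H_\infty$, we place in this horoball a chain of tangent balls running from the contact point to $\xi_{k+1}$. If $H=1$, we use the horoball itself. We then open a catenoidal neck at each new contact. The new necks are much smaller than the old ones, so the old solution hardly moves, and the process converges.

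Desingularizing balanced configurations of spheres goes back to Kapouleas \cite{Ka} (see \cite{BK} for higher dimensions) and, in conformal geometry, to Schoen \cite{Sc}. Connected sums at tangencies, and the addition of one thin Delaunay end to a nondegenerate surface in $\R^3$, are due to Mazzeo, Pacard and Pollack \cite{MPP1,MPP2}. We use the flux of Korevaar, Kusner and Solomon \cite{KKS}, and weighted spaces on the catenoid as in Fakhi and Pacard \cite{FP}. Each neck acts on the adjacent spheres through a small source term, in the spirit of the inner--outer gluing of del Pino, Kowalczyk and Wei \cite{dPKW}.

Two points require new arguments. First, a chain has infinitely many balancing equations, and errors in them could accumulate and move its endpoint. The solvable group fixing the endpoint acts simply transitively on $X$. We use it both to position the spheres and to prescribe the flux through each neck. The endpoint is then fixed by construction, and the equations at different necks decouple at leading order. The inverse function theorem in $\ell^\infty$ solves them and also gives the nondegeneracy needed for the next step. Second, when $H=1$ the new horosphere may touch the old solution at several points. We open only one neck, and we prove that the gap it creates dominates the deformation it causes. This removes the other contacts.

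The proof of Theorem~\ref{thm:A} uses reflections in hyperplanes, which exist only in the real case. We do not prove its analogue in the other rank one spaces, but we expect that Theorem~\ref{thm:2} is sharp there too.

\begin{conjecture}
If $X$ is a complex, quaternionic or octonionic hyperbolic space, $H>H_\infty$ and $\Lambda$ is one point, then $\mathcal M_{H,\Lambda}(X)=\varnothing$.
\end{conjecture}

The paper is organized as follows. Section~\ref{sec:not} collects the notation. Section~\ref{sec:blocks} describes spheres and horospheres as building blocks, and Section~\ref{sec:necks} constructs the necks. In Section~\ref{sec:approx} we define admissible configurations and assemble them into hypersurfaces. In Section~\ref{sec:gluing} we solve the resulting equations and prove both theorems. The appendices contain the linear analysis on the catenoid and on geodesic spheres.

\section{Notations}\label{sec:not}

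The following conventions hold throughout.
\begin{itemize}
\item The largest sectional curvature of $X$ is $-1$. We set $m=0,1,3,7$ in the real, complex, quaternionic and octonionic cases. Then $H_\infty=1+m/n$.
\item The mean curvature $H_{\partial B}$ of the boundary of a domain $B$ is positive for balls, and $\nu$ is the outer unit normal. Metric balls are written $\mathbb B_R(p)$.
\item We fix $o\in X$ and identify $T_oX=\R^n\times\R$, with $\be=(0,1)$. The isometry group acts transitively on unit tangent vectors.
\item $a_s$ are the transvections along the geodesic $\exp_o(s\be)$, and $\xi$ is its endpoint as $s\to+\infty$.
\item $t$ is the Busemann function at $\xi$ with $t(a_so)=s$. Its Hessian is negative definite on $(\nabla t)^\perp$. The sets $\{t\geq T\}\cup\{\xi\}$ are compact in $\overline X$ and shrink to $\xi$ as $T\to\infty$.
\item $S=N\{a_s\}_{s\in\R}$ is the Iwasawa group fixing $\xi$, and $\mathfrak s$ is its Lie algebra of Killing fields. The group $S$ acts simply transitively on $X$ and changes $t$ by constants, and $N$ preserves $t$. In particular, $\langle K,\nabla t\rangle$ is constant for $K\in\mathfrak s$.
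\item In the \emph{spherical case} $H>H_\infty$, the radius $\rho$ is defined by $nH=(n-m)\coth\rho+2m\coth2\rho$, and $B^\pm$ are the closed balls of radius $\rho$ centered at $a_{\pm\rho}o$.
\item In the \emph{horospherical case} $X=\Hy^{n+1}$, $H=1$, we set $B^+=\{t\geq0\}$, and $B^-$ is its image under the geodesic symmetry at $o$.
\item $\alpha\in(0,1)$ is a fixed H\"older exponent. The constants $C,c>0$ never depend on the neck parameter $\eps$.
\end{itemize}
In both cases $B^\pm$ are strictly convex, meet only at $o$, and have boundaries of mean curvature $H$.

\section{Building blocks}\label{sec:blocks}

\subsection{Spheres and horospheres}
We identify the geodesic sphere of radius $\rho$ with $\Sp^n$ by $\theta\mapsto\exp_o(\rho\theta)$. The next fact is known (see \cite{BLP}), and we include a short proof in Appendix~\ref{app:B}.

\begin{lemma}\label{lm:sphere}
The kernel of the Jacobi operator of a geodesic sphere in $X$ consists of the linear functions $\langle\lambda,\theta\rangle$, $\lambda\in\R^{n+1}$.
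\end{lemma}

In the horospherical case we use the half-space model $\{(x,z):z>0\}$, with $o=(0,1)$ and $t=\log z$. Put $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $C^{k,\alpha}_\delta(\R^n)$ be the usual weighted H\"older space, in which $|\nabla^lw|\leq C\langle x\rangle^{\delta-l}$. Set
\[
\mathcal W=C^{6,\alpha}_{-1/2}(\R^n)\quad(n\geq3),\qquad
\mathcal W=C^{6,\alpha}_{-1/2}(\R^2)\oplus\R\log\langle x\rangle\quad(n=2).
\]
For $s\in\R$ and $w\in\mathcal W$, let $B(s,w)=\{z\geq e^{s+w(x)}\}$.

\begin{lemma}\label{lm:horo}
The map $\mathcal N(s,w)=ne^{-2(s+w)}(H_{\partial B(s,w)}-1)$ is smooth from a neighborhood of $0$ in $\R\times\mathcal W$ to $C^{4,\alpha}_{-5/2}(\R^n)$. Moreover, $\mathcal N(s,0)=0$, and $D_w\mathcal N(s,0)=\Delta$ is an isomorphism.
\end{lemma}

\begin{proof}
With $z=e^{s+w}$ and $V=(1+|\nabla z|^2)^{1/2}$, we have $nH_{\partial B}=z\operatorname{div}(\nabla z/V)+n/V$. Hence
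\[
\mathcal N=\Delta w+\Big(1-\frac n2\Big)|\nabla w|^2+O\big(z^2|\nabla w|^2(|\nabla^2w|+|\nabla w|^2)\big).
\]
For $n\geq3$ the nonlinear terms are $O(\langle x\rangle^{-3})$. For $n=2$ the quadratic term vanishes, and $z\leq C\langle x\rangle^{1/8}$ for small $w$. The remainder is then $O(\langle x\rangle^{-15/4})$, which leaves room for the logarithms produced by differentiating in $w$.

It is standard that $\Delta:C^{6,\alpha}_{-1/2}\to C^{4,\alpha}_{-5/2}$ is bijective for $n\geq3$, and injective with range $\{\int f=0\}$ for $n=2$. In the latter case $\int\Delta\log\langle x\rangle=2\pi$.
\end{proof}

\subsection{Almost round domains}

\begin{definition}
A closed domain is \emph{$\eta$-close} to $B^\pm$ if it agrees near $\overline{\mathbb B}_1(o)$ with the image of $B^\pm$ under a diffeomorphism at $C^3$ distance less than $\eta$ from the identity. A closed domain $B$ with connected $C^3$ boundary is \emph{$\eta$-round} if $h^{-1}B$ is $\eta$-close to $B^-$ for every $p\in\partial B$ and every isometry $h$ taking $(o,\be)$ to $(p,\nu(p))$.
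\end{definition}

For small $\eta$, such a domain has positive definite second fundamental form, so it is convex. Small $C^{6,\alpha}$ perturbations of a ball of radius $\rho$ are $\eta$-round. So are the domains $B(s,w)$ for small $(s,w)$. Indeed, move a boundary point $(x_0,z_0)$ to $(0,1)$ by a similarity. The derivatives $\nabla^lw$ become $z_0^l\nabla^lw$, and these are $O(\|w\|)$ at bounded hyperbolic distance from that point.

\begin{lemma}\label{lm:three}
There are $d_0,\eta_0>0$ with the following property. If three $\eta_0$-round domains have pairwise intersections of diameter at most $d_0$, then no ball of radius $d_0$ meets all three boundaries.
\end{lemma}

\begin{proof}
Fix $d_1<1/2$ so small that $B^-$ fills more than $9/20$ of the volume of $\mathbb B_{d_1}(o)$. Let $d_0,\eta_0\ll d_1$. An $\eta_0$-round domain whose boundary meets $\mathbb B_{d_0}(p)$ then fills more than $2/5$ of $\mathbb B_{d_1}(p)$. Three such domains cannot have overlaps of volume $O(d_0^{n+1})$.
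\end{proof}

We fix $d_0$ and $\eta_0$, with $d_0<\rho$ in the spherical case.

\section{Catenoidal necks}\label{sec:necks}

\subsection{Discs of constant mean curvature}
We work in the chart $(x,z)\mapsto\exp_o(\kappa x,\kappa z)$, where $\kappa>0$ is small. Set $r=|x|$, $D=\{r\leq1\}$ and $Q=D\times[-1,1]$. Let $\mathrm g_\kappa$ be $\kappa^{-2}$ times the metric of $X$ in this chart. It is smooth in $\kappa$ up to $\kappa=0$, where it is Euclidean, and it agrees with the Euclidean metric to first order at the origin.

Let $\mathcal H^+_\kappa(u)$ and $\mathcal H^-_\kappa(u)$ be the mean curvatures for $\mathrm g_\kappa$ of the graph of $u$, viewed as the boundary of the region above it and below it, respectively. Mean curvature $H$ in $X$ means $\mathcal H_\kappa^\pm(u)=\kappa H$.

Write $\jet u=(u(0),\nabla u(0))$, and let $\Pi$ be the projection onto spherical harmonics of degree at least two on $\partial D$. The linearization of $\mathcal H^\pm_0$ at $0$ is $\pm\Delta/n$. Therefore both maps
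\begin{equation}\label{eq:twomaps}
u\mapsto\big(\mathcal H_\kappa^\pm(u),\,u|_{\partial D}\big),\qquad
u\mapsto\big(\mathcal H_\kappa^\pm(u),\,\Pi u|_{\partial D},\,\jet u\big)
\end{equation}
have invertible differentials on $C^{2,\alpha}(D)$ at $\kappa=0$, $u=0$. For all small $\kappa$ they are injective on one fixed ball about $0$, whose elements we call \emph{flat}. For small $(\kappa,\psi)$, there are flat solutions $P^\pm(\kappa,\psi)$ and $v^\pm(\kappa,\psi)$ of $\mathcal H^\pm_\kappa=\kappa H$, smooth in $(\kappa,\psi)$, such that
\[
P^\pm|_{\partial D}=\psi,\qquad\Pi v^\pm|_{\partial D}=\Pi\psi,\qquad\jet v^\pm=0.
\]

In $Q$, the hypersurfaces $\partial B^\pm$ are graphs of functions $\pm\frac\kappa2\mathrm{II}(x,x)+O(\kappa^2)$ with zero jet, where $\mathrm{II}$ is positive definite. We fix $\kappa_0\leq d_0/100$, small in terms of $X$ and $H$. Let $\psi_0^\pm$ be the boundary values of these graphs for $\kappa=\kappa_0$.

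The parameters of a neck are $\bp=(\kappa,\psi^+,\psi^-)$. They range over a ball $\mathcal P\subset\R\times C^{2,\alpha}(\partial D)^2$ about $(\kappa_0,\psi_0^+,\psi_0^-)$. We take it so small that $\kappa_0/2<\kappa<2\kappa_0$ and that $v^\pm=v^\pm(\kappa,\psi^\pm)$ satisfy
\begin{equation}\label{eq:convex}
\|v^\pm\|_{C^{2,\alpha}}\leq C\kappa_0,\qquad\nabla^2(v^+-v^-)\geq c\kappa_0,
\end{equation}
with constants independent of $\kappa_0$. We write $O_2(\cdot)$ for a bound that holds uniformly on $\mathcal P$, together with two derivatives in $\bp$.

\subsection{Construction of the neck}
Define $\phi(\sigma)$ by $\phi^{n-1}=\cosh((n-1)\sigma)$. Let $\mathcal C_\eps$ be the part $\{r\leq1\}$ of the Euclidean catenoid
\[
(\sigma,\omega)\in\R\times\Sp^{n-1}\longmapsto\eps\Big(\phi(\sigma)\,\omega,\ \int_0^\sigma\phi^{2-n}\Big).
\]
On it $r=\eps\phi$, and the metric is $r^2(d\sigma^2+d\omega^2)$. It is the union of two graphs $\pm c_\eps(r)$, where $c_\eps'=((r/\eps)^{2n-2}-1)^{-1/2}$ and $c_\eps(\eps)=0$. For $r\geq3\eps$,
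\begin{equation}\label{eq:cat}
c\eps\leq c_\eps\leq C\eps^{3/4}r^{1/4},\qquad|\nabla^lc_\eps|\leq C_l\,\eps r^{-l}\quad(l\geq1).
\end{equation}
Let $\|\varphi\|_{k,\delta}$ be the supremum, over bands of unit length in $\sigma$, of $r^{-\delta}$ times the $C^{k,\alpha}$ norm of $\varphi$ for the metric $d\sigma^2+d\omega^2$. The following lemma is proved in Appendix~\ref{app:A}.

\begin{lemma}\label{lm:linear}
For small $\eps$, the Jacobi operator $\mathcal J$ of $\mathcal C_\eps$ has a right inverse $\zeta\mapsto\varphi$ such that $\|\varphi\|_{2,5/4}\leq C\|\zeta\|_{0,-3/4}$ and $\Pi\varphi=0$ on both boundary components.
\end{lemma}

Our necks will contain a \emph{waist} $\partial\Theta$, where $\Theta$ is a disc in $\{z=0\}$. Let $\mathbf n$ be the upward conormal of the neck along its waist, and $\nu_\Theta$ the upward normal of $\Theta$. The \emph{flux} of a Killing field $K$ is
\[
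\mu(K)=\int_{\partial\Theta}\langle K,\mathbf n\rangle-nH\int_\Theta\langle K,\nu_\Theta\rangle,
\]
computed in the metric of $X$. We put $\tau(\eps)=|\Sp^{n-1}|(\kappa_0\eps)^{n-1}$.

\begin{proposition}\label{prop:neck}
There is $\eps_0>0$ such that, for $\eps\leq\eps_0$ and $\bp\in\mathcal P$, there exist an embedded hypersurface $\mathcal A\subset Q$ diffeomorphic to $[0,1]\times\Sp^{n-1}$ with mean curvature $H$ in $X$, functions $f^\pm$ on $D$, and vectors $\ell^\pm\in\R^{n+1}$, with the following properties.
\begin{itemize}
\item[(i)] $f^\pm$ is supported in $\{1/3\leq r\leq1/2\}$, and $f^\pm=O_2(\eps^{3/4})$ in $C^{10}(D)$.
\item[(ii)] $\ell^\pm=\jet P^\pm(\kappa,\psi^\pm)+O_2(\eps^{3/4})$.
\item[(iii)] For each Killing field $K$, $\ \tau(\eps)^{-1}\mu(K)=(\kappa/\kappa_0)^{n-1}\langle K(o),\be\rangle+O_2(\eps)$.
\item[(iv)] Suppose that $\ell^\pm=0$, and that $U^\pm$ are flat functions with $U^\pm|_{\partial D}=\psi^\pm$ and $\mathcal H^\pm_\kappa(U^\pm)=\kappa(H+f^\pm)$. Then $\mathcal A\cap\{r\geq1/2\}$ is the union of the graphs of $U^+$ and $U^-$ over $\{r\geq1/2\}$.
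\end{itemize}
\end{proposition}

\begin{proof}
We divide the proof into four steps.

\medskip\noindent\textbf{Step 1:} The approximate neck.

Fix a rotationally invariant transverse vector field $Z$ on the complete catenoid of waist radius one, and transplant it to $\mathcal C_\eps$ without changing its length. We require that $Z$ is the unit normal pointing to the side of the axis for $r\leq2\eps$, and that $Z=\pm\be$ on the upper and lower sheets for $r\geq3\eps$. Let $\mathscr H(\kappa,\varphi)$ be the mean curvature for $\mathrm g_\kappa$ of $\mathcal C_\eps$ displaced by $\varphi Z$, viewed as the boundary of the side containing the axis.

The operator $L=D_\varphi\mathscr H(0,0)$ is $\frac1n\mathcal J$ composed with multiplication by the normal component of $Z$. Hence Lemma~\ref{lm:linear} gives a right inverse $\mathcal R$ of $L$ with the same properties. After dilation by $1/r$, the bands of $\mathcal C_\eps$ have uniformly bounded geometry. So, for small $\|\varphi\|_{2,1}$ and $\delta\in\{5/4,2\}$,
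\begin{equation}\label{eq:DH}
\|(D_\varphi\mathscr H(\kappa,\varphi)-L)\dot\varphi\|_{0,\delta-2}\leq C(\kappa+\|\varphi\|_{2,1})\|\dot\varphi\|_{2,\delta}.
\end{equation}
Since $r^\delta\leq r$, all further derivatives of $D_\varphi\mathscr H$ are uniformly bounded in these norms as well.

Let $\chi_0$ be a cutoff that vanishes on $[0,3]$ and equals one on $[4,\infty)$. Set $W=\pm\chi_0(r/\eps)v^\pm$ on the two sheets. Since $\jet v^\pm=0$, we have $\|W\|_{2,2}\leq C\kappa_0$. We claim that
\begin{equation}\label{eq:error}
E:=\mathscr H(\kappa,W)-\kappa H=O_2(\eps^{3/4})\quad\text{in the norm }\|\cdot\|_{0,-3/4}.
\end{equation}
For $r\leq5\eps$, we have $\mathscr H(\kappa,0)=O(\eps)$, and $W$ contributes $O(1)$. Thus $E=O(1)$ there. For $r\geq4\eps$, write $\mathcal H^+_\kappa(u)=\mathrm a_\kappa(x,u,\nabla u):\nabla^2u+\mathrm b_\kappa(x,u,\nabla u)$. We have $\mathcal H_\kappa^+(v^+)=\kappa H$ and $\mathrm a_0(\nabla c_\eps):\nabla^2c_\eps=0$. Hence, on the upper sheet,
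\[
E=\big[\mathrm a_\kappa(x,v^++c_\eps,\nabla v^++\nabla c_\eps)-\mathrm a_0(\nabla c_\eps)\big]:\nabla^2c_\eps+O(c_\eps+|\nabla c_\eps|).
\]
The bracket is $O(r)$, so \eqref{eq:cat} gives $E=O((\eps/r)^{3/4})$, also in the scaled H\"older norm. The lower sheet is treated in the same way. The $\bp$-derivatives of $v^\pm$ have zero jet, and the $\kappa$-derivatives of $\mathrm g_\kappa$ vanish to first order at the origin. So the same bounds hold after differentiating in $\bp$, which proves \eqref{eq:error}.

\medskip\noindent\textbf{Step 2:} The exact neck.

Set $\Psi(\bp,\zeta)=\mathscr H(\kappa,W+\mathcal R\zeta)-\kappa H$. Since $\kappa_0$ is small, \eqref{eq:DH} gives $\|D_\zeta\Psi-I\|\leq1/2$ for $\|\zeta\|_{0,-3/4}\leq\kappa_0$. By the contraction principle, $\Psi(\bp,\zeta)=0$ has a solution with $\|\zeta\|\leq2\|E\|$. At this solution the first two partial derivatives of $\Psi$ in $\bp$ are $O(\eps^{3/4})$, by \eqref{eq:error} and the bounds on the derivatives of $D_\zeta\Psi$. Implicit differentiation then gives
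\begin{equation}\label{eq:phi}
\varphi:=\mathcal R\zeta=O_2(\eps^{3/4})\quad\text{in the norm }\|\cdot\|_{2,5/4}.
\end{equation}
We define $\mathcal A$ as $\mathcal C_\eps$ displaced by $(W+\varphi)Z$.

\medskip\noindent\textbf{Step 3:} Embeddedness and flux.

For $r\leq5\eps$ we have $W+\varphi=O_2(\eps^2)$. After dilation by $1/\eps$, this part of $\mathcal A$ is an $O_2(\eps)$ perturbation in $C^2$ of a fixed piece of the catenoid, so it is embedded. The part $r\geq4\eps$ consists of the graphs of $u^\pm=v^\pm\pm(c_\eps+\varphi)$. By \eqref{eq:convex}, \eqref{eq:cat} and \eqref{eq:phi},
\[
u^+-u^-\geq c(r^2+\eps)-C\eps^{3/4}r^{5/4}\geq(c-C\eps^{3/8})(r^2+\eps)>0.
\]
As the displacement is vertical for $r\geq3\eps$, it follows that $\mathcal A$ is embedded.

The field $Z$ is horizontal at $r=\eps$, so the image of $\{r=\eps\}$ bounds a disc $\Theta\subset\{z=0\}$ of area $O_2(\eps^n)$. In $X$, the waist has measure $|\Sp^{n-1}|(\kappa\eps)^{n-1}(1+O_2(\eps))$. Along it, $\langle K,\mathbf n\rangle=\langle K(o),\be\rangle+O_2(\eps)$. This proves (iii).

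\medskip\noindent\textbf{Step 4:} The source terms.

Let $\bar u^\pm=P^\pm(\kappa,u^\pm|_{\partial D})$. Let $\chi$ be a cutoff equal to one for $r\leq1/3$ and to zero for $r\geq1/2$. Define
\[
\tilde u^\pm=\chi\bar u^\pm+(1-\chi)u^\pm,\qquad
f^\pm=\kappa^{-1}\mathcal H_\kappa^\pm(\tilde u^\pm)-H,\qquad
\ell^\pm=\jet\big(P^\pm(\kappa,\psi^\pm)-\bar u^\pm\big).
\]
By \eqref{eq:cat} and \eqref{eq:phi}, $u^\pm-v^\pm=O_2(\eps^{3/4})$ in $C^{2,\alpha}(\{r\geq1/8\})$. Consequently,
\begin{equation}\label{eq:ubar}
\bar u^\pm-v^\pm=O_2(\eps^{3/4})\quad\text{in }C^{2,\alpha}(D),
\end{equation}
which gives (ii). The functions $u^\pm$, $\bar u^\pm$ and $v^\pm$ solve the same elliptic equation. Interior Schauder estimates, applied to their differences and to the $\bp$-derivatives of these, give the same bounds in $C^{12}(\{1/4\leq r\leq3/4\})$. This gives (i).

For (iv), note that $\Pi u^\pm|_{\partial D}=\Pi\psi^\pm$. If $\ell^\pm=0$, the injectivity of the second map in \eqref{eq:twomaps} gives $P^\pm(\kappa,\psi^\pm)=\bar u^\pm$. Hence $\tilde u^\pm$ and $U^\pm$ have the same boundary values and the same mean curvature. The injectivity of the first map gives $U^\pm=\tilde u^\pm$.
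\end{proof}

\subsection{Separation of the sheets}
The next estimate is needed only in the horospherical case.

\begin{lemma}\label{lm:gap}
In the situation of Proposition~\ref{prop:neck}(iv), let $\gamma=\min_D(U^+-U^-)$. Then $\gamma>0$ for small $\eps$, and $\|f^\pm\|_{C^{10}}=o(\gamma)$ as $\eps\to0$, uniformly in $\bp$.
\end{lemma}

\begin{proof}
Consider $d=\bar u^+-u^+$ on $\{4\eps\leq r\leq1\}$. Subtracting the two equations gives
\[
\mathrm a_\kappa(x,u^+,\nabla u^+):\nabla^2d+b_1\cdot\nabla d+b_0d=0,\qquad|b_0|+|b_1|\leq C\kappa_0,
\]
where we used $\|\bar u^+\|_{C^2}\leq C\kappa_0$. The equation is uniformly elliptic, since $|\nabla u^+|\leq1$. As $\kappa_0$ is small, $2-r^2$ is a positive strict supersolution. Hence $d/(2-r^2)$ obeys the maximum principle.

We have $d=0$ at $r=1$. At $r=4\eps$, we have $u^+\geq c\eps$ and $\partial_ru^+\geq c$, while \eqref{eq:ubar} gives $\nabla\bar u^+=O(\eps^{3/4})$ and $\bar u^+=\bar u^+(0)+O(\eps^{7/4})$. So the radial derivative of $d/(2-r^2)$ is negative there, which excludes a minimum on the inner boundary. Therefore $d\geq0$. Evaluating at $r=4\eps$ and using the maximum principle again, we obtain
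\begin{equation}\label{eq:d}
\bar u^+(0)\geq c\eps,\qquad0\leq d\leq2\bar u^+(0).
\end{equation}

Take any sequence with $\eps\to0$ and $\bp\in\mathcal P$. Along a subsequence, $d/\bar u^+(0)$ converges locally uniformly on $D\setminus\{0\}$. The limit is a bounded solution of a linear elliptic equation whose coefficients are smooth across the origin, and it vanishes on $\partial D$. Since $n\geq2$, the singularity is removable. The limit is then zero by the maximum principle. By interior estimates, $d=o(\bar u^+(0))$ uniformly on $\{r\geq1/4\}$ and in $C^{12}(\{1/4\leq r\leq3/4\})$. Thus $f^+$ and $U^+-\bar u^+$ are $o(\bar u^+(0))$.

The same holds on the lower sheet, with $-\bar u^-(0)$ in place of $\bar u^+(0)$. Finally, \eqref{eq:convex} and \eqref{eq:ubar} give
\[
\min_D(\bar u^+-\bar u^-)\geq\bar u^+(0)-\bar u^-(0)-C\eps^{3/2}.
\]
Together with \eqref{eq:d}, this yields $\gamma\geq\frac12(\bar u^+(0)-\bar u^-(0))$ for small $\eps$.
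\end{proof}

\section{Approximate solutions}\label{sec:approx}

\subsection{Admissible configurations}
A \emph{configuration} is a countable tree with the following data. Each vertex $\iota$ carries a closed domain $B_\iota\subset X$, called a \emph{block}. Each edge $e$, oriented from $e_-$ to $e_+$, carries an isometry $h_e$, a scale $\kappa_e$ and a number $\eps_e\leq\eps_0$. We set
\[
p_e=h_eo,\qquad\bv_e=dh_e(\be),\qquad Q_e=h_e\exp_o(\kappa_eQ).
\]

\begin{definition}
A configuration is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[$(\mathscr A_1)$] Every block is $\eta$-round.
\item[$(\mathscr A_2)$] For every edge, $|\kappa_e-\kappa_0|<\eta$ and $h_e^{-1}B_{e_\pm}$ is $\eta$-close to $B^\pm$.
\item[$(\mathscr A_3)$] Nonadjacent blocks are disjoint, and $B_{e_-}\cap B_{e_+}$ lies in the interior of $Q_e$.
\end{itemize}
\end{definition}

Here $\eta\leq\eta_0$ is fixed once and for all. We take it so small that $(\mathscr A_2)$ has the following consequence. In the chart of $Q_e$, the sets $\partial B_{e_\pm}$ are graphs of flat functions $U^\pm_e$, and
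\[
\bp_e=\big(\kappa_e,\,U_e^+|_{\partial D},\,U^-_e|_{\partial D}\big)\in\mathcal P.
\]
Proposition~\ref{prop:neck}, applied to $(\eps_e,\bp_e)$ and transported by $h_e$, defines $\mathcal A_e$, $f^\pm_e$, $\ell^\pm_e$ and $\mu_e$. We regard $f_e^\pm(x)$ as a function on $\partial B_{e_\pm}$, extended by zero outside $Q_e$. Let $F_\iota$ be the sum of these functions on $\partial B_\iota$.

Since $Q_e\subset\mathbb B_{3\kappa_0}(p_e)$, Lemma~\ref{lm:three} applies to any three blocks of an admissible configuration. Hence the blocks form a locally finite family, and $\mathbb B_{d_0}(p_e)$ meets no boundary other than $\partial B_{e_\pm}$. Two distinct edges involve at least three blocks, so
\begin{equation}\label{eq:sep}
\dist(p_e,p_{e'})\geq d_0/2\quad\text{for }e\neq e'.
\end{equation}

\subsection{The associated hypersurface}

\begin{lemma}\label{lm:surgery}
Consider an admissible configuration such that $\ell_e^\pm=0$ for all $e$, and $H_{\partial B_\iota}=H+F_\iota+\beta_\iota$ for all $\iota$, where $\beta_\iota$ vanishes on every $Q_e$. Then
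\[
\Sigma=\Big(\bigcup_\iota\partial B_\iota\setminus\bigcup_eQ_e\Big)\cup\bigcup_e\mathcal A_e
\]
is a connected, properly embedded hypersurface. Its mean curvature is $H$ on the necks and $H+\beta_\iota$ on the remaining part of $\partial B_\iota$. If $B_\iota$ is compact and $K$ is a Killing field, then
\begin{equation}\label{eq:balance}
\sum_{e_+=\iota}\mu_e(K)-\sum_{e_-=\iota}\mu_e(K)=n\int_{\partial B_\iota}\beta_\iota\langle K,\nu\rangle.
\end{equation}
\end{lemma}

\begin{proof}
The pieces fit together by Proposition~\ref{prop:neck}(iv). Outside the cylinders $Q_e$, the boundaries are disjoint by $(\mathscr A_3)$. The cylinders are disjoint, and $\Sigma\cap Q_e=\mathcal A_e$ is embedded. Properness follows from local finiteness. Removing a locally finite family of disjoint discs from $\partial B_\iota$ leaves it connected, so $\Sigma$ is connected.

Let $\Sigma_\iota$ be the part of $\Sigma$ bounded by the waists of the necks at $\iota$. The tangential divergence of $K$ vanishes, so
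\[
\int_{\partial\Sigma_\iota}\langle K,\mathbf n_{\rm out}\rangle+n\int_{\Sigma_\iota}(H+\beta_\iota)\langle K,\nu\rangle=0.
\]
Since $\operatorname{div}K=0$, the integral of the normal component of $K$ over the cycle formed by $\Sigma_\iota$ and the discs $\Theta$ is zero. These two identities give \eqref{eq:balance}.
\end{proof}

\subsection{The first contact with a horoball}

\begin{lemma}\label{lm:contact}
Consider an admissible configuration and a point $\xi'\in\partial_\infty X\setminus\partial_\infty(\bigcup B_\iota)$. There are a vertex $\iota$ and an isometry $h$ with $h\xi=\xi'$ such that the following hold.
\begin{itemize}
\item[(i)] The horoball $O=h\{t\geq0\}$ meets finitely many blocks, each in a single point of $\partial O$.
\item[(ii)] The point $p=ho$ lies in $B_\iota$ and in no other block, and $h^{-1}B_\iota$ is $\eta$-close to $B^-$.
\item[(iii)] $\dist(p,p_e)\geq d_0/2$ for every edge $e$.
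\end{itemize}
\end{lemma}

\begin{proof}
Let $t'$ be a Busemann function increasing towards $\xi'$. Its superlevel sets meet the union of the blocks in compact sets. So $t'$ attains its maximum on this union, at some $p\in\partial B_\iota$, and there $\nu(p)=\nabla t'(p)$. Choose $h$ taking $(o,\be)$ to $(p,\nu(p))$.

The intersection of $O$ with a block is a convex subset of $\partial O$, so it contains at most one point. This gives (i). If $p$ belonged to two blocks, they would be adjacent, $p$ would lie in their cylinder, and their outer normals at $p$ would agree. But in that cylinder the normals are almost opposite. Together with $(\mathscr A_1)$, this gives (ii). For (iii), apply Lemma~\ref{lm:three} to $B_{e_-}$, $B_{e_+}$ and $hB^+\subset O$.
\end{proof}

\section{Gluing technique}\label{sec:gluing}

We call a zero of a $C^1$ map between Banach spaces \emph{nondegenerate} if the differential there is an isomorphism. Such a zero persists under $C^1$-small perturbations. That is, maps converging in $C^1$ on a neighborhood of it eventually have nondegenerate zeros converging to it.

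Fix a $(2n+1)$-dimensional submanifold $\mathcal B$ of the isometry group through the identity, such that $b\mapsto(bo,db(\be))$ is a local chart of the unit tangent bundle. Let $\xi_1,\xi_2,\dots$ be distinct ideal points. We will choose isometries $\Gamma_i$ with $\Gamma_i\xi=\xi_i$, and we write $t_i=t\circ\Gamma_i^{-1}$ and $\mathfrak s_i=(\Gamma_i)_*\mathfrak s$. Sections~\ref{ssec:system} and~\ref{ssec:chain} concern the spherical case.

\subsection{The infinite-dimensional balancing system}\label{ssec:system}
At stage $k\geq2$, the vertices are the pairs $(i,j)$ with $1\leq i\leq k$ and $j\geq1$. Those with the same $i$ form the $i$-th \emph{chain}. For $(i,j)\neq(1,1)$ there is one edge ending at $(i,j)$, which we also call $(i,j)$. It starts at $(i,j-1)$ if $j\geq2$, and at a vertex $\pi(i)$ of an earlier chain if $j=1$. All edges $(i,j)$ with the same $i$ have the same neck parameter $\eps_i$.

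The data $\Gamma_i,\pi(i),\eps_i$ are never changed once chosen. We take $\Gamma_1$ so that $\Gamma_1a_so$ runs from $\xi_2$ to $\xi_1$. We set $\Gamma_2=\Gamma_1Ia_{2\rho}$, where $I$ is the geodesic symmetry at $o$, and $\pi(2)=(1,1)$.

The unknowns at $(i,j)$ are
\[
y_{i,j}\in S,\qquad b_{i,j}\in\mathcal B,\qquad\kappa_{i,j}\in\R,\qquad\lambda_{i,j}\in\R^{n+1},\qquad w_{i,j}\in C^{6,\alpha}(\Sp^n),
\]
with $w_{i,j}$ orthogonal to the linear functions. At the root $(1,1)$ we omit $b$ and $\kappa$, require $y_{1,1}\in N$, and add one real unknown $s$. They define the configuration
\begin{gather*}
G_{i,1}=\Gamma_iy_{i,1},\qquad G_{i,j}=G_{i,j-1}a_{2\rho}y_{i,j},\qquad h_{i,j}=G_{i,j}a_{-\rho}b_{i,j},\\
B_{i,j}=G_{i,j}\{\exp_o(R\theta):\theta\in\Sp^n,\ 0\leq R\leq\rho+w_{i,j}(\theta)\}.
\end{gather*}
In fixed charts centered at $y=b=1$ and $\kappa=\kappa_0$, the unknowns form a point $\bx$ of a Banach space $\mathcal X_k$ with the supremum norm.

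Fix a small $\eta_1>0$, independent of $k$. If $\|\bx\|<\eta_1$, then $(\mathscr A_1)$ holds, and $(\mathscr A_2)$ and $(\mathscr A_3)$ hold for consecutive blocks of a chain. Moreover, the centers $o_{i,j}=G_{i,j}o$ satisfy
\begin{equation}\label{eq:chain}
t_i(o_{i,j+1})-t_i(o_{i,j})\geq\tfrac32\rho,\qquad\dist(o_{i,j},o_{i,j+1})\leq3\rho,\qquad B_{i,j}\subset\mathbb B_{5\rho/4}(o_{i,j}).
\end{equation}
Thus nonconsecutive blocks of a chain are disjoint, and the $i$-th chain converges to $\xi_i$, uniformly in $\bx$. Since the $\xi_i$ are distinct, only a fixed finite set of pairs of blocks from different chains can meet. Therefore
\[
\mathcal U_k=\{\bx\in\mathcal X_k:\ \|\bx\|<\eta_1\text{ and the configuration is admissible}\}
\]
is open.

Fix a smooth function $\beta\geq0$ on $\Sp^n$, not identically zero, supported where the distance from $\exp_o(\rho\theta)$ to $a_{-\rho}o$ lies in $(d_0/8,d_0/4)$. Each block has an edge $e$ with $p_e$ within $\kappa_0$ of $G_{i,j}a_{-\rho}o$. For the root, this is the edge $(2,1)$. By \eqref{eq:sep}, the support of $\beta$ on each block avoids all the cylinders.

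Let $\mathcal D_{i,j}$ be the set of $l\leq k$ such that $\pi(l)=(i,j')$ with $j'\geq j$. Put $\mu_{1,1}=0$, $q_2=e^s$, and $q_i=1$ for $i\neq2$. Our system is
\begin{align}
H_{\partial B_{i,j}}-H-F_{i,j}&=\beta(\theta)\langle\lambda_{i,j},\theta\rangle&&\text{in }C^{4,\alpha}(\Sp^n),\tag{$\mathscr S_1$}\label{S1}\\
\ell^\pm_{i,j}&=0&&\text{for }(i,j)\neq(1,1),\tag{$\mathscr S_2$}\label{S2}\\
\frac1{\tau(\eps_i)}\Big(\mu_{i,j}-\sum_{l\in\mathcal D_{i,j}}\mu_{l,1}\Big)\big((G_{i,j})_*K\big)&=q_i\langle K(o),\be\rangle&&\text{for }K\in\mathfrak s.\tag{$\mathscr S_3$}\label{S3}
\end{align}
We write it as $\mathscr F_k(\bx)=0$, with the supremum norm on the target.

The map $\mathscr F_k$ is $C^1$ on $\mathcal U_k$. To see this, note that differentiating $U_e^\pm$ in the unknowns costs one derivative of $w$. So $\bp_e$ is a $C^2$ function of finitely many unknowns. Since $f_e^\pm\in C^{10}$, the same is true of $F_{i,j}\in C^{4,\alpha}$. With finitely many exceptions, the equations at $(i,j)$ involve only $s$ and the unknowns at $(i,j-1)$, $(i,j)$ and $(i,j+1)$. They are given by a map that is independent of $j$ and has bounded first and second derivatives.

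\begin{lemma}\label{lm:multipliers}
If $\bx\in\mathcal U_k$ and $\mathscr F_k(\bx)=0$, then all $\lambda_{i,j}$ vanish.
\end{lemma}

\begin{proof}
Since $G_{i,j}\in\Gamma_iS$, equation \eqref{S3} says that
\[
\mu_{i,j}(K)-\sum_{l\in\mathcal D_{i,j}}\mu_{l,1}(K)=q_i\tau(\eps_i)\langle K,\nabla t_i\rangle\quad\text{for }K\in\mathfrak s_i.
\]
The right-hand side is a constant independent of $j$. Subtracting the equations for $j$ and $j+1$, we see that the left-hand side of \eqref{eq:balance} vanishes on $\mathfrak s_i$ for $\iota=(i,j)$. Hence
\[
\int_{G_{i,j}^{-1}\partial B_{i,j}}\beta\,\langle\lambda_{i,j},\theta\rangle\langle K,\nu\rangle=0\quad\text{for all }K\in\mathfrak s.
\]
Choose $K$ with $K(o)=\lambda_{i,j}$. The component of a Killing field along a geodesic is constant, so $\langle K,\nu\rangle=\langle\lambda_{i,j},\theta\rangle+O(\eta_1|\lambda_{i,j}|)$. The integral is therefore at least $c|\lambda_{i,j}|^2$.
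\end{proof}

\subsection{Adding a chain}\label{ssec:chain}

\begin{proposition}\label{prop:chain}
For small $\eps_1=\eps_2$, the map $\mathscr F_2$ has a nondegenerate zero in $\mathcal U_2$. Moreover, let $\bx_k\in\mathcal U_k$ be a nondegenerate zero of $\mathscr F_k$. Then $\pi(k+1)$ and $\Gamma_{k+1}$ can be chosen so that, for all small $\eps_{k+1}$, the map $\mathscr F_{k+1}$ has a nondegenerate zero in $\mathcal U_{k+1}$. This zero tends to $(\bx_k,0)$ as $\eps_{k+1}\to0$.
\end{proposition}

\begin{proof}
We begin with the second assertion.

\medskip\noindent\textbf{Step 1:} The limit system.

Apply Lemma~\ref{lm:contact} to $\xi_{k+1}$, and set $i=k+1$, $\pi(i)=\iota$ and $\Gamma_i=ha_\rho$. At the point $(\bx_k,0)$, the new blocks are tangent balls contained in $\{p\}\cup\operatorname{int}O$. Hence $(\bx_k,0)\in\mathcal U_{k+1}$.

Let $\eps=\eps_i\to0$. The old equations change in two ways. The source $f^-_{i,1}$ is added to \eqref{S1} at $\pi(i)$, and the flux $\mu_{i,1}$ enters finitely many equations \eqref{S3}. These terms are $O(\eps^{3/4})$ and $O(\eps^{n-1})$ in $C^1$. By Proposition~\ref{prop:neck}, the new equations converge in $C^1$, uniformly in $j$, to
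\begin{gather}
H_{\partial B_{i,j}}-H=\beta\langle\lambda_{i,j},\theta\rangle,\label{eq:L1}\\
\jet P^\pm(\kappa_{i,j},U^\pm_{i,j}|_{\partial D})=0,\label{eq:L2}\\
(\kappa_{i,j}/\kappa_0)^{n-1}\,\bv_{i,j}=q_i\nabla t_i(p_{i,j}).\label{eq:L3}
\end{gather}
More precisely, the limit of \eqref{S3} is \eqref{eq:L3} paired with the fields $(G_{i,j})_*K$, $K\in\mathfrak s$, which span $T_{p_{i,j}}X$. Thus, near $(\bx_k,0)$, the map $\mathscr F_{k+1}(\bx,\mathbf y)$ converges in $C^1$ to a map of the form $(\mathscr F_k(\bx),\mathscr G(\bx,\mathbf y))$.

At $(\bx_k,0)$, the block $B_{\pi(i)}$ has mean curvature $H$ near the new cylinder. This follows from Lemma~\ref{lm:multipliers} and Lemma~\ref{lm:contact}(iii). Therefore, as long as $\bx=\bx_k$ and all $w_{i,j}=0$, we have $P^\pm(\kappa_{i,j},U^\pm_{i,j}|_{\partial D})=U^\pm_{i,j}$. Equation \eqref{eq:L2} then says that both boundaries pass through $p_{i,j}$ orthogonally to $\bv_{i,j}$. In particular, $\mathscr G(\bx_k,0)=0$.

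\medskip\noindent\textbf{Step 2:} $D_{\mathbf y}\mathscr G(\bx_k,0)$ is an isomorphism.

Equation \eqref{eq:L1} involves only $(w_{i,j},\lambda_{i,j})$. Its linearization is invertible, by Lemma~\ref{lm:sphere} and the positivity of the matrix $\int\beta\,\theta\otimes\theta$. Once the $w_{i,j}$ are fixed, equations \eqref{eq:L2} and \eqref{eq:L3} at an edge involve only the unknowns $(y,b,\kappa)$ of that edge. They are $3n+3$ equations in $3n+3$ unknowns.

Consider an element of the kernel of their linearization. Let $\dot p$ be the variation of $p_{i,j}$, and $\dot\bv$ the covariant variation of $\bv_{i,j}$. The lower equation in \eqref{eq:L2} shows that $\dot p$ is tangent to the lower block and that $\dot\bv=\nabla_{\dot p}\nu$. Equation \eqref{eq:L3} gives $\dot\kappa=0$ and $\dot\bv=\nabla_{\dot p}\nabla t_i$. Hence
\begin{equation}\label{eq:key}
\langle\nabla_{\dot p}\nu,\dot p\rangle-\nabla^2t_i(\dot p,\dot p)=0.
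\end{equation}
This quadratic form is positive definite, so $\dot p=0$ and $\dot\bv=0$. The upper equation in \eqref{eq:L2} says that $o_{i,j}=\exp_{p_{i,j}}(\rho\bv_{i,j})$. It follows that $\dot y=0$.

So the differential is triangular with respect to the splitting into $(w,\lambda)$ and $(y,b,\kappa)$. Its diagonal blocks are invertible, and they are the same for all $j\geq2$. It is therefore invertible for the supremum norm. Thus $(\bx_k,0)$ is a nondegenerate zero of $(\mathscr F_k,\mathscr G)$, and the second assertion follows.

\medskip\noindent\textbf{Step 3:} The first two chains.

For $k=2$ and $\bx=0$, the blocks form a line of tangent balls, so $0\in\mathcal U_2$. Let $\eps_1=\eps_2\to0$. The system converges in $C^1$ to \eqref{eq:L1}--\eqref{eq:L3} for $i=1,2$, except that \eqref{S3} at the root becomes
\begin{equation}\label{eq:root}
(\kappa_{2,1}/\kappa_0)^{n-1}\langle K,\bv_{2,1}\rangle+\langle K,\nabla t_1\rangle=0\quad\text{for }K\in\mathfrak s_1.
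\end{equation}
The origin solves this limit system.

As before, we first solve the linearization of \eqref{eq:L1}. Next consider the square system formed by \eqref{eq:root} and the equations of the edge $(2,1)$, in the unknowns $s$, $y_{1,1}$ and $(y,b,\kappa)_{2,1}$. By \eqref{eq:L2} and \eqref{eq:L3}, the center $o_{1,1}$ lies on the geodesic through $p_{2,1}$ and $\xi_2$. Along this geodesic $\langle K,\nabla t_2\rangle$ is constant. So, modulo the equations of the edge, \eqref{eq:root} reads
\[
\nabla t_1(o_{1,1})+e^s\nabla t_2(o_{1,1})=0.
\]
Its linearization is $(\nabla^2t_1+\nabla^2t_2)\dot o_{1,1}+\dot s\,\nabla t_2=0$. Since $y_{1,1}\in N$, the vector $\dot o_{1,1}$ is orthogonal to the axis. Both Hessians are negative definite on such vectors, so $\dot o_{1,1}=0$ and $\dot s=0$. The argument of Step~2 now applies to the edge $(2,1)$, and then to all remaining edges. Hence the origin is a nondegenerate zero of the limit system.
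\end{proof}

\subsection{Adding a horosphere}
We turn to the horospherical case. At stage $k\geq1$ the vertices are $1,\dots,k$. For each $i\geq2$ there is an edge from a vertex $\pi(i)<i$ to $i$, with scale $\kappa_0$ and neck parameter $\eps_i$. The unknowns are $w_i\in\mathcal W$ and, for $i\geq2$, also $s_i\in\R$ and $b_i\in\mathcal B$. We set
\[
s_1=0,\qquad B_i=\Gamma_iB(s_i,w_i),\qquad h_i=\Gamma_ib_i.
\]
Define $\mathcal X_k$ and $\mathcal U_k$ as before, with $\eta_1$ so small that $(\mathscr A_1)$ holds. The closure of $B_i$ in $\overline X$ is $B_i\cup\{\xi_i\}$. Any neighborhood of it contains the blocks defined by nearby values of the unknowns, so $\mathcal U_k$ is open.

By Lemma~\ref{lm:horo}, no balancing equations are needed. The system $\mathscr F_k=0$ is now
\begin{equation}\label{eq:horosystem}
\mathcal N(s_i,w_i)=ne^{-2(s_i+w_i)}F_i\quad(i\geq1),\qquad\ell_i^\pm=0\quad(i\geq2).
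\end{equation}
It is defined and $C^1$ wherever $\|\bx\|<\eta_1$ and $(\mathscr A_2)$ holds. For $k=1$ and any choice of $\Gamma_1$, the origin is a nondegenerate zero.

\begin{proposition}\label{prop:horo}
The second assertion of Proposition~\ref{prop:chain} also holds for the system \eqref{eq:horosystem}.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lm:contact} to $\xi_{k+1}$, and set $i=k+1$, $\pi(i)=\iota$ and $\Gamma_i=h$. Then $(\mathscr A_1)$ and $(\mathscr A_2)$ hold near $(\bx_k,0)$.

\medskip\noindent\textbf{Step 1:} Solving the equations.

As $\eps_i\to0$, the old equations converge in $C^1$ to $\mathscr F_k=0$. The new ones converge to
\[
\mathcal N(s_i,w_i)=0,\qquad\jet P^\pm(\kappa_0,U_i^\pm|_{\partial D})=0.
\]
The point $(\bx_k,0)$ is a solution. By Lemma~\ref{lm:horo}, the first equation determines $w_i$. For $\bx=\bx_k$ and $w_i=0$, the remaining $2n+2$ equations in $(s_i,b_i)$ say that
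\[
p_i\in\partial B_\iota,\qquad\bv_i=\nu(p_i),\qquad t_i(p_i)=s_i,\qquad\bv_i=\nabla t_i(p_i).
\]
Their linearization is injective, by \eqref{eq:key}. Hence, for small $\eps_i$, the map $\mathscr F_{k+1}$ has a nondegenerate zero $(\bx',w_i,s_i,b_i)$ tending to $(\bx_k,0)$.

\medskip\noindent\textbf{Step 2:} Verification of $(\mathscr A_3)$.

Since $\bx'\in\mathcal U_k$, only pairs involving $B_i$ need to be checked. Fix a compact neighborhood $V$ of the finitely many points where $O$ meets the old blocks. For small $\eps_i$, the block $B_i$ misses the other blocks outside $V$.

Let $\gamma$ be given by Lemma~\ref{lm:gap} for the new edge. Both $\mathscr F_k(\bx')$ and $\mathcal N(s_i,w_i)$ are bounded by a constant times the $C^{10}$ norms of $f_i^\pm$. The invertibility of $D\mathscr F_k(\bx_k)$ and Lemma~\ref{lm:horo} give
\[
\|\bx'-\bx_k\|+\|w_i\|\leq C\big(\|f_i^+\|_{C^{10}}+\|f_i^-\|_{C^{10}}\big)=o(\gamma).
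\]
Consequently, inside $V$ we have $t_i\leq o(\gamma)$ on the old blocks, $t_i=s_i+o(\gamma)$ on $\partial B_i$, and $t_i\geq s_i-o(\gamma)$ on $B_i$.

Consider the vertical segment through $p$ in the chart of the new cylinder. Along it, $t_i$ increases at a rate bounded below by a positive constant. The lower sheet meets this segment at distance $o(\gamma)$ from $p$, where $t_i(p)=0$. The upper sheet meets it at least $\gamma$ higher. Therefore $s_i\geq c\gamma$. For small $\eps_i$, the block $B_i$ thus misses all the old blocks inside $V$ as well.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:2} and of existence in Theorem~\ref{thm:1}(ii)]
Let $\xi_1,\xi_2,\dots$ be a finite or infinite sequence of distinct points, dense in $\Lambda$. We apply Proposition~\ref{prop:chain} repeatedly in the spherical case, and Proposition~\ref{prop:horo} in the horospherical case. At every stage we obtain an admissible configuration with
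\begin{equation}\label{eq:final}
H_{\partial B_\iota}=H+F_\iota,\qquad\ell_e^\pm=0.
\end{equation}
In the spherical case this uses Lemma~\ref{lm:multipliers}. If $\Lambda$ is finite, Lemma~\ref{lm:surgery} and elliptic regularity finish the proof. Assume now that $\Lambda$ is infinite.

\medskip\noindent\textbf{Claim 1:} The choices can be made so that the configurations converge to an admissible configuration satisfying \eqref{eq:final}.

Given $\bx_k$, choose $\delta_k>0$ such that the closed ball of radius $\delta_k$ about $\bx_k$ lies in $\mathcal U_k$. After the first stage, also require $\delta_k\leq\delta_{k-1}/2$. Then choose $\eps_{k+1}\leq2^{-k}$ so small that $\|\bx_{k+1}-(\bx_k,0)\|\leq\delta_k/2$. For each $k$, the components in $\mathcal X_k$ of the later solutions converge to a point of that closed ball.

Each admissibility condition involves at most two blocks, so the limit configuration is admissible. For a fixed edge, $f_e^\pm$ and $\ell_e^\pm$ depend continuously on finitely many unknowns. The sources created after stage $k$ have disjoint supports and size $O(2^{-3k/4})$. Hence \eqref{eq:final} passes to the limit, which proves the claim.

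By Lemma~\ref{lm:surgery}, we obtain a connected, properly embedded hypersurface $\Sigma$ of constant mean curvature $H$. It is smooth by elliptic regularity.

\medskip\noindent\textbf{Claim 2:} $\partial_\infty\Sigma=\Lambda$.

Let $T_i$ be the union of the blocks of the $i$-th chain, or the block $B_i$ in the horospherical case. Then $\partial_\infty T_i=\partial_\infty(\partial T_i)=\{\xi_i\}$. The hypersurface $\Sigma$ is at finite Hausdorff distance from the union of the boundaries of the blocks. So the closed set $\partial_\infty\Sigma$ contains every $\xi_i$, and hence contains $\Lambda$.

For the converse, we join each point of $T_i$ to $\xi_i$ by a curve. In the horospherical case we use the geodesic ray, which lies in $B_i$. In the spherical case we use the broken geodesic through the successive centers. By \eqref{eq:chain}, the curve stays within a fixed distance of $T_i$, and its length inside $\mathbb B_l(o)$ is at most $Cl$ for $l\geq1$. These bounds are independent of $i$.

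Fix an integer $R\geq1$. By local finiteness, all these curves avoid $\mathbb B_R(o)$ once $i$ is large. Since the curvature is at most $-1$, such a curve subtends at $o$ an angle of at most
\[
\sum_{l\geq R}\frac{C(l+1)}{\sinh l},
\]
which tends to zero as $R\to\infty$. So, seen from $o$, the set $T_i$ lies within an angle $o(1)$ of $\xi_i$ as $i\to\infty$. Since $\Lambda$ is closed, every ideal accumulation point of $\bigcup T_i$ lies in $\Lambda$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:1}]
Let $H>1$. Sets with at least two points are covered by Theorem~\ref{thm:2}. The empty set is the asymptotic boundary of a geodesic sphere, and a single point is excluded by Theorem~\ref{thm:A}.

Let $H=1$. It remains to exclude $\Lambda=\varnothing$. In that case $\Sigma$ would be compact. At a point of $\Sigma$ farthest from $o$, comparison with a geodesic sphere would give $|H|>1$.
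\end{proof}

\appendix

\section{Linear analysis on the catenoid}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{lm:linear}]
Define $T>0$ by $\eps\phi(T)=1$. On $[-T,T]\times\Sp^{n-1}$ we have $r^2\mathcal J=\mathcal L$, where
\[
\mathcal L=\phi^{2-n}\partial_\sigma(\phi^{n-2}\partial_\sigma)+\Delta_\omega+n(n-1)\phi^{2-2n}.
\]
By scaling, it suffices to solve $\mathcal L\varphi=\zeta$ with a bound independent of $T$, using the weight $\phi^{5/4}$ on both sides. By local Schauder estimates, it is enough to bound $\|\varphi(\sigma,\cdot)\|_{L^2}$ in this weight. Let $\mathcal L_\lambda$ be the operator obtained by replacing $\Delta_\omega$ with $-\lambda$.

\medskip\noindent\textbf{Case 1:} Spherical harmonics of degree $0$ and $1$.

Here $\lambda=0$ or $\lambda=n-1$. We solve the ordinary differential equation with zero Cauchy data at $\sigma=0$. As $\sigma\to+\infty$, its coefficients converge exponentially to constants. The limiting characteristic roots are $\{0,2-n\}$ or $\{1,1-n\}$. So the propagator from $\sigma'$ to $\sigma\geq\sigma'\geq0$ is $O(e^{9(\sigma-\sigma')/8})$. Since $\phi$ is comparable to $e^{|\sigma|}$, Duhamel's formula gives the bound for $\sigma\geq0$. The case $\sigma\leq0$ is symmetric.

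\medskip\noindent\textbf{Case 2:} Spherical harmonics of degree at least $2$.

Here $\lambda\geq2n$, and we impose $\varphi=0$ at $\sigma=\pm T$. From $(\phi')^2=\phi^2-\phi^{4-2n}$ we obtain
\[
\mathcal L_\lambda\phi^a=\Big[a(a+n-2)-\lambda+\big(n(n-1)-a(a-1)\big)\phi^{2-2n}\Big]\phi^a.
\]
In particular,
\[
\mathcal L_{2n}\phi^{1-n}=-(n+1)\phi^{1-n},\qquad\mathcal L_{2n}\phi^{5/4}\leq\big(-2+n(n-1)\phi^{2-2n}\big)\phi^{5/4}.
\]
For a large constant $M=M(n)$, the function $\Phi=\phi^{5/4}+M\phi^{1-n}$ therefore satisfies $\mathcal L_{2n}\Phi\leq-\phi^{5/4}$.

Let $Y(\sigma)=\|\varphi(\sigma,\cdot)\|_{L^2}$. Where $Y>0$, we have $\mathcal L_{2n}Y\geq-\|\zeta(\sigma,\cdot)\|_{L^2}$. Evaluating at a positive maximum of $Y/\Phi$ gives
\[
Y\leq\Phi\,\sup_\sigma\big(\phi^{-5/4}\|\zeta(\sigma,\cdot)\|_{L^2}\big).
\]
This is the required bound. It also shows uniqueness, so existence follows from the Fredholm alternative.
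\end{proof}

\section{Nondegeneracy of geodesic spheres}\label{app:B}

\begin{proof}[Proof of Lemma~\ref{lm:sphere}]
The sphere is homogeneous, so its Jacobi operator is its Laplacian plus a constant. The normal component of a Killing field $K$ is $\langle K(o),\theta\rangle$. Hence all linear functions lie in the kernel, and it suffices to show that they form a full eigenspace of the Laplacian. For $m=0$ the sphere is round and this is clear.

For $m\geq1$, the induced metric is $\sinh^2\!\rho\,(g_{\rm hor}+\cosh^2\!\rho\,g_{\rm ver})$. Here $g_{\rm hor}+g_{\rm ver}$ is the round metric, split along the Hopf fibration with totally geodesic fibers $\Sp^m$. The Laplacian of the induced metric is
\[
\sinh^{-2}\!\rho\,\big(\Delta_{\Sp^n}-\tanh^2\!\rho\,\Delta_{\rm ver}\big),
\]
and the fiber Laplacian $\Delta_{\rm ver}$ commutes with $\Delta_{\Sp^n}$. On spherical harmonics of degree $l$, we have $-\Delta_{\rm ver}\leq l(l+m-1)$, with equality for $l=0,1$. After multiplication by $\sinh^2\!\rho$, the eigenvalues in degree $l$ are thus at least
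\[
l(n-m)+l(l+m-1)\cosh^{-2}\!\rho,
\]
with equality for $l=0,1$. This expression is strictly increasing in $l$. So the eigenvalue of the linear functions occurs in no other degree.
\end{proof}

\end{document}
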